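\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,enumitem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\Nv}{\mathrm{N}v}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\mumax}{\hat\mu_{\max}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Intersections with special cycles]{On intersections with special cycles of arbitrary codimension}
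\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An abelian variety over a number field can acquire a CM factor modulo a prime. At an ordinary prime, its Serre-Tate coordinates measure how far this factor lifts. We bound the total length of these liftings over the primes of good reduction.

For a point of a unitary Shimura variety of signature $(r,s)$ and the Kudla-Rapoport cycles of index at most $N$, the bound is $N^{(r+s)/s}(h+\log N)$, where $h$ is the Faltings height. Its exponent is that of the $s$-th root of the degree of the cycles, $s$ being their codimension. We use the basic Newton stratum to show that the exponent is optimal for every signature. As an application, an abelian variety with no geometric endomorphisms besides $\Z$ receives a nonzero map of size at most $N$ from a given CM abelian variety modulo only $O(N^2)$ primes, whatever the two dimensions are.
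\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a global counterpart of the lifting problems of Serre-Tate theory. Given a decomposition of the special fiber of an abelian scheme, one asks how much of it survives in mixed characteristic.

For $p$-divisible groups there is a good local answer. Katz \cite{Katz79} attached a filtration to each break point of the Newton polygon that lies on the Hodge polygon. Moonen \cite{Moonen}, Hong \cite{Hong} and Shankar-Zhou \cite{SZ} studied the lifting of such filtrations in the presence of additional structures, and the resulting Serre-Tate theory on Shimura varieties. A factor of the abelian variety itself, however, usually lifts only to a finite order. For an abelian variety over a number field we may then ask at how many primes a factor of bounded degree appears, and to what order it lifts. This is a question about the intersection of an arithmetic curve on a Shimura variety with special cycles.

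We first recall earlier work. For special \emph{divisors} the intersection is controlled by a height, which is roughly proportional to the degree of the divisor. This underlies the work of Elkies \cite{Elkies}, Charles \cite{Charles} and Shankar-Shankar-Tang-Tayou \cite{SSTT}. In higher codimension the intersection is a greatest common divisor, and Vojta's conjecture suggests that it should be much smaller \cite{Silverman}. The model for such a saving is the theorem of Bugeaud-Corvaja-Zannier \cite{BCZ} on the torus. Campagna and Dill \cite{CD} observed that supersingular primes obstruct its most naive modular analogue. We know of no earlier bound for special cycles on Shimura varieties that improves with the codimension. We prove one with the best possible exponent.

We now set up the statements. Let $k$ be an imaginary quadratic field of discriminant $d_k$, let $K\supset k$ be a number field, and let $E_0/K$ be an elliptic curve with an action of $\cO_k$ which induces the inclusion $k\subset K$ on $\Lie E_0$. Let $B/K$ be an abelian variety of dimension $n$ with an action of $\cO_k$. Let $L$ be a symmetric ample line bundle on $B$ whose Rosati involution induces conjugation on $k$. The \emph{signature} $(r,s)$ of $B$ records the multiplicities in $\Lie B$ of the inclusion and of its conjugate. We assume $r,s\geq1$. We call $B$ \emph{semistable for its signature} if every nonzero $\cO_k$-stable abelian subvariety of $B_{\bar K}$ has a signature $(r',s')$ with $r'/(r'+s')\leq r/n$. This holds, for instance, if $B$ is geometrically simple.

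For a finite place $v$, let $p_v$ be the residue characteristic and $\Nv$ the norm. Let $\breve\cO_v$ be the completed maximal unramified extension of the local ring, with uniformizer $\pi_v$. If $B$ and $E_0$ have good reduction at $v$, we let $i_v(N)$ be the supremum of the integers $m\geq1$ for which there is an $\cO_k$-linear homomorphism
\[ u\colon E_0\longrightarrow B\quad\text{over }\breve\cO_v/\pi_v^m,\qquad 0<\deg u^*L\leq N,\]
and we put $i_v(N)=0$ if there is none. Thus $i_v(N)$ is the highest order of contact at $v$ between the point $[B]$ and a branch of one of the Kudla-Rapoport cycles $Z(1),\dots,Z(N)$ of \cite{KR}. At an ordinary place, $u$ lifts modulo $\pi_v^m$ exactly when the Serre-Tate coordinates $q(ux,y)$ are all congruent to $1$ modulo $\pi_v^m$ \cite[Theorem 2.1]{Katz81}. In characteristic zero these cycles have codimension $s$ and total degree of order $N^n$.

\begin{mainthm}\label{A}
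Assume that $B$ is semistable for its signature. For every $N\geq2$,
\[ \frac1{[K:\Q]}\sum_v i_v(N)\log\Nv\ \leq\ C\,N^{n/s}\Big(\max\{1,h_F(B)\}+\log (N|d_k|)\Big).\]
The sum is over the places of good reduction with $p_v>N$ and $p_v\nmid d_k$. Here $h_F$ is the stable Faltings height, and $C$ depends only on $n$ and $h^0(B,L)$.
\end{mainthm}

In particular, for fixed $B$ only $O(N^{n/s})$ places have $i_v(N)>0$.

\begin{mainthm}\label{B}
For every $k$ and every signature $(r,s)$ with $r,s\geq1$, there is a $B$ as in Theorem \ref{A} for which the sum is at least $cN^{n/s}$ for all large $N$, with $c>0$.
\end{mainthm}

The next result needs no additional structure on the abelian variety, and it allows CM factors of any dimension. If $(A_0,L_0)$ and $(A,L)$ are polarized abelian varieties, we say that $f\colon A_0\to A$ has \emph{size at most $N$} when the class $NL_0-f^*L$ is nef.

\begin{mainthm}\label{C}
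Let $(A_0,L_0)$ and $(A,L)$ be polarized abelian varieties over a number field $K$. Suppose that $A_0$ has an action of $\cO_E$, where $E$ is a CM field of degree $2\dim A_0$. Assume that every field factor of the center of $\End(A_{\bar K})\otimes\Q$ is either totally real or linearly disjoint from $E$. Then there are only $O(N^2)$ places $v$ for which a nonzero homomorphism $A_{0,\bar v}\to A_{\bar v}$ of size at most $N$ exists between the geometric special fibers.
\end{mainthm}

The implied constant depends on the two polarized varieties and on $K$. The exponent $2$ cannot be lowered in any dimension of $A$ (see \ref{sharpSiegel}).

Theorems \ref{A} and \ref{C} are special cases of one inequality. Let $(B,L)$ now be any abelian variety of dimension $n$ over $K$ with a symmetric ample line bundle, and let $U\subset\Lie B$ be a $K$-subspace of dimension $t$ with $0<t<n$. In \ref{defs} we define the semistability of the pair $(B,U)$ and a height $h(B,U)$. In \ref{defm} we define an order of contact $m_v(N)$, which measures how far an abelian subvariety of $B_{\bar v}$ of normalized degree at most $N$ lifts while remaining tangent to $U$.

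\begin{mainthm}\label{D}
If $(B,U)$ is semistable, then for every $N\geq2$,
\[ \frac1{[K:\Q]}\sum_v m_v(N)\log\Nv\ \leq\ C\,N^{n/(n-t)}\big(h(B,U)+\log N\big).\]
The sum is over all places of good reduction, and $C$ depends only on $n$ and $h^0(B,L)$.
\end{mainthm}

To prove this we consider the Taylor expansions of theta functions along $U$. In characteristic zero, a zero estimate shows that a truncated expansion determines the theta function. Modulo $\pi_v^m$, a small abelian subvariety tangent to $U$ forces the matrix of Taylor coefficients to lose half of its rank. Its maximal minors are then highly divisible at all such places at once, and the product formula bounds the total divisibility.

The framework is Bost's slope method \cite{Bost96a}, developed for the period theorem of Masser and W\"ustholz \cite{MW}, together with Philippon's zero estimate \cite{Philippon}. Expansions along a subspace were used in this framework by Graftieaux \cite{Graftieaux} and Bost \cite{Bost01}, following the Chudnovskys, to exploit the integrality of a formal subgroup. Extracting divisibility from a loss of rank is the principle of Gallagher's larger sieve \cite{Gallagher} and of the $p$-adic determinant method \cite{HB}. What we add is the rank bound of Lemma \ref{rank} and its use for special cycles.

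We should state what is not proved here. The central problem about the reductions of a fixed abelian variety is the distribution of their Newton polygons, including Serre's conjecture on ordinary primes. Our results do not settle it, and they give no new bound for the number of supersingular primes. The proof of Theorem \ref{B} shows why: superspecial places produce homomorphisms of degree about $p^{s/n}$, which is exactly where Theorem \ref{A} becomes trivial. The method also does not treat factors without complex multiplication.

The paper is organized as follows. Section 2 collects the results that we use from Arakelov theory and transcendence theory. Section 3 proves Theorem \ref{D}. Section 4 proves Theorems \ref{A} and \ref{B} and applies the former to the supersingular factors that occur at inert primes. Section 5 proves Theorem \ref{C}.

\section{Preliminaries}

In Sections 2 and 3, $B$ is an abelian variety of dimension $n$ over a number field $K$, $L$ is a symmetric ample line bundle on $B$, and $\chi=h^0(B,L)$. The subspace $U\subset\Lie B$ has dimension $t$ with $0<t<n$. The letters $C,C_1,C_2$ denote constants $\geq1$ that depend only on $n$ and $\chi$. The value of $C$ may change from line to line.

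\subsection{Hermitian vector bundles}$ $

\subsubsection{}
We normalize $|\pi_v|_v=\Nv^{-1}$. Arakelov degrees $\adeg$ and maximal slopes $\mumax$ of hermitian vector bundles over $\cO_K$ are divided by $[K:\Q]$, so that they are invariant under extension of $K$. Let $\cE,\cF$ be two such bundles and let $\phi\colon\cE_K\to\cF_K$ be injective, with $\cE$ of rank $\nu$. The slope inequality \cite[\S4.1]{Bost01} says that
\begin{equation}\label{slope}
\adeg\cE\leq\nu\,\mumax(\cF)+\frac1{[K:\Q]}\Big(\sum_{v\nmid\infty}\log\|\wedge^\nu\phi\|_v+\nu\sum_{\sigma\colon K\to\C}\log\|\phi\|_\sigma\Big).
\end{equation}
We give $\Sym^j\cF$ the quotient metric of $\cF^{\otimes j}$. If $\cF$ has rank at most $n$, then
\begin{equation}\label{sym}
\mumax(\Sym^j\cF)\leq j\big(\mumax(\cF)+C\big);
\end{equation}
see the appendix of \cite{Graftieaux}.

\subsection{Theta functions}$ $

\subsubsection{}\label{MB}
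Let $D\geq1$. After a finite extension of $K$, the pair $(B,L^D)$ has a Moret-Bailly model $(\cB,\cM)$ \cite[\S4]{Bost96b}. Here $\cB$ is a smooth semistable group scheme over $\cO_K$ extending $B$, and it is an abelian scheme at the places of good reduction. The hermitian line bundle $\cM$ extends $L^D$, has translation invariant curvature, and is isometrically trivialized along the zero section. The module $\cE=H^0(\cB,\cM)$ is projective of rank $\nu=\chi D^n$. Endow it with the $L^2$-metrics for the Haar probability measures. By loc.\ cit., its slope is $-\frac12h_F(B)+\frac14\log\nu$ up to an additive constant depending only on $n$. In particular,
\begin{equation}\label{degE}
\adeg\cE\geq-C\nu\max\{1,h_F(B)\}.
\end{equation}

\subsubsection{}
The Riemann forms of $L$ (not of $L^D$) make $\Lie\cB$ a hermitian vector bundle. For $\sigma\colon K\to\C$, let $\rho_\sigma$ be the length of a shortest nonzero period of $B_\sigma$. We use the following two estimates:
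\begin{align}
\frac1{[K:\Q]}\sum_\sigma\rho_\sigma^{-2}&\leq C\max\{1,h_F(B)\},\label{matrix}\\
\mumax\big((\Lie\cB)^\vee\big)&\leq C\max\{1,h_F(B)\}.\label{cotangent}
\end{align}
The first is Masser's matrix lemma \cite{Masser}, and the second is due to Bost and Graftieaux \cite{Graftieaux}. See \cite{GR} for explicit forms of both.

\subsection{Semistable subspaces}$ $

\subsubsection{}\label{defs}
For an abelian subvariety $B'\subset B_{\bar K}$, put $d_U(B')=\dim(U_{\bar K}\cap\Lie B')$. If $B'\neq0$, its \emph{slope} is $d_U(B')/\dim B'$. We say that $(B,U)$ is \emph{semistable} if all slopes are at most $t/n$.

With $\cB$ as above, give $\cU=U\cap\Lie\cB$ the induced metrics and put
\[ h(B,U)=\max\{1,\ h_F(B),\ \mumax(\cU^\vee)\}.\]
This depends neither on $D$ nor on the extension of $K$.

\begin{lemma}\label{maxslope}
Among the abelian subvarieties of $B_{\bar K}$ of maximal slope there is a largest one. It is stable under every isogeny $\alpha\colon B_{\bar K}\to B_{\bar K}$ with $d\alpha(U_{\bar K})=U_{\bar K}$.
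\end{lemma}

\begin{proof}
Let $B_1$ and $B_2$ have the maximal slope $\mu$, and let $B_3$ be the identity component of $B_1\cap B_2$. Since $\Lie B_3=\Lie B_1\cap\Lie B_2$, we have
\[ d_U(B_1+B_2)\geq d_U(B_1)+d_U(B_2)-d_U(B_3)\geq\mu\dim(B_1+B_2).\]
So $B_1+B_2$ also has slope $\mu$, which gives the first claim. The second follows because $\alpha$ preserves dimensions and slopes.
\end{proof}

\begin{lemma}\label{zero}
Assume that $(B,U)$ is semistable. There is a constant $C_1$ such that, for every $D\geq1$, every nonzero section of $L^D$ vanishes at the origin along $U$ to order less than $C_1D^{n/t}$.
\end{lemma}

\begin{proof}
The bundle $L^4$ gives a projectively normal embedding of $B$, of degree $4^nn!\chi$. The fourth power of a nonzero section of $L^D$ is therefore given by a homogeneous polynomial of degree $D$ which does not vanish identically on $B$. Suppose that it vanishes to order at least $nT_0+1$ at the origin along $U$. Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Philippon}, applied with the set $\{0\}$, gives an abelian subvariety $B'\neq B_{\bar K}$ with
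\[ \binom{T_0+t'}{t'}D^{\dim B'}\leq CD^n,\qquad t'=t-d_U(B').\]
Semistability gives $t'\geq(t/n)(n-\dim B')>0$. Hence $T_0^{t'}\leq CD^{nt'/t}$, and so $T_0\leq CD^{n/t}$.
\end{proof}

\section{Abelian subvarieties tangent to a subspace}

\subsection{The local rank bound}$ $

\subsubsection{}\label{defm}
Let $v$ be a place of good reduction. Let $\cB_v$ be the abelian scheme over $\breve\cO_v$ extending $B$, and let $\cU_v\subset\Lie\cB_v$ be the direct summand determined by $U$. Put $R_m=\breve\cO_v/\pi_v^m$. We define $m_v(N)$ to be the supremum of the integers $m\geq1$ for which there are an abelian scheme $\Gamma$ over $R_m$, of some relative dimension $d\geq1$, and a homomorphism $u\colon\Gamma\to\cB_v\otimes R_m$ such that
\begin{enumerate}[label=(\roman*)]
\item $du$ is injective on the closed fiber, and $du(\Lie\Gamma)\subset\cU_v\otimes R_m$;
\item $h^0(\Gamma_0,u^*L)\leq N^d$, where $\Gamma_0$ is the closed fiber.
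\end{enumerate}
If there is no such $m$, we put $m_v(N)=0$. By (i), $u$ is finite on the closed fiber and $d\leq t$.

We regard elements of the Lie algebra of a commutative group scheme as commuting invariant derivations, and we use multi-index notation for their products.

\begin{lemma}\label{rank}
Let $R$ be an artinian local ring, $\cB$ an abelian scheme over $R$, and $\cM$ an ample line bundle on $\cB$ with a generator $\theta_0$ near the zero section. Let $u\colon\Gamma\to\cB$ be a homomorphism of abelian schemes which is finite on the closed fiber $\Gamma_0$. Let $\delta_1,\dots,\delta_d\in\Lie\Gamma$ and $\partial_1,\dots,\partial_t\in\Lie\cB$ satisfy $\partial_i=du(\delta_i)$ for $i\leq d$. Then for every $T\geq1$ the map
\[ H^0(\cB,\cM)\longrightarrow\bigoplus_{|\alpha|<T}R,\qquad\theta\longmapsto\big(\partial^\alpha(\theta/\theta_0)(0)\big)_\alpha\]
factors through a free $R$-module of rank at most $h^0(\Gamma_0,u^*\cM)\,T^{t-d}$.
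\end{lemma}

\begin{proof}
Write $\alpha=(\gamma,\beta)$, where $\gamma$ involves the first $d$ indices and $\beta$ the other $t-d$. Consider the truncated divided power algebra
\[ S=\bigoplus_{|\beta|<T}R\,z^{[\beta]},\qquad z^{[\beta]}z^{[\beta']}=\binom{\beta+\beta'}{\beta}z^{[\beta+\beta']},\]
where $z^{[\beta]}=0$ for $|\beta|\geq T$. It is an artinian local ring, free over $R$ of rank at most $T^{t-d}$.

By the Leibniz rule, $f\mapsto\sum_\beta(\partial^\beta f)z^{[\beta]}$ is a homomorphism of sheaves of $R$-algebras $\cO_\cB\to\cO_\cB\otimes_RS$. It is the identity modulo a nilpotent ideal, so it defines a morphism $\cB_S\to\cB$. Composing with $u_S$, we get a morphism $\psi\colon\Gamma_S\to\cB$ with
\[ \psi^*f=\sum_{|\beta|<T}u^*(\partial^\beta f)\,z^{[\beta]}.\]

The restriction of $\psi^*\cM$ to the closed fiber of $\Gamma_S$ is the ample bundle $u^*\cM$, which has no higher cohomology. Hence $P=H^0(\Gamma_S,\psi^*\cM)$ is free over $S$ of rank $h^0(\Gamma_0,u^*\cM)$. It is therefore free over $R$, with rank bounded as in the statement.

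Since $u$ is a homomorphism, we have $\delta_i\circ u^*=u^*\circ\partial_i$ for $i\leq d$. So $\partial^\gamma\partial^\beta(\theta/\theta_0)(0)$ is the coefficient of $z^{[\beta]}$ in
\[ \delta^\gamma\big(\psi^*\theta/\psi^*\theta_0\big)(0)\in S.\]
This expression is defined and $R$-linear when $\psi^*\theta$ is replaced by any element of $P$. Thus the map factors through $P$.
\end{proof}

The divided powers are what allow $T$ to exceed the residue characteristic.

\begin{lemma}\label{minors}
Let $J$ be a matrix over $\breve\cO_v$ with $\nu$ columns. If the linear map $J\bmod\pi_v^m$ factors through a free $R_m$-module of rank at most $\nu/2$, then every $\nu\times\nu$ minor of $J$ has valuation at least $m\nu/2$.
\end{lemma}

\begin{proof}
Lifting the two factors, we can write $J=J'+\pi_v^mJ''$ with $J',J''$ integral and $J'$ of rank at most $\nu/2$. Expand a minor by multilinearity in the columns. Each nonzero term takes at least $\nu/2$ columns from $\pi_v^mJ''$.
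\end{proof}

\subsection{The global inequality}$ $

We now prove Theorem \ref{D}. Write $h=h(B,U)$. Fix a finite set $\Sigma$ of places of good reduction, and for each $v\in\Sigma$ a pair $(\Gamma,u)$ over $R_{m_v}$ as in \ref{defm}. It is enough to bound
\[ I=\frac1{[K:\Q]}\sum_{v\in\Sigma}m_v\log\Nv.\]
We may extend $K$. Indeed, if $w\mid v$ has ramification index $e$, base change gives a pair of length $em_v$ at $w$, and $I$ is unchanged.

\subsubsection{Choice of parameters}
Let $C_1$ be as in Lemma \ref{zero}. Put
\[ C_2=2(2C_1)^t,\qquad D=\big\lceil(C_2N)^{t/(n-t)}\big\rceil,\qquad T=\big\lceil C_1D^{n/t}\big\rceil.\]
Then $D\leq T\leq CN^{n/(n-t)}$. Moreover $ND/T\leq ND^{-(n-t)/t}\leq C_2^{-1}$ and $T^t\leq(2C_1)^tD^n$. With $\nu=\chi D^n$, it follows that
\begin{equation}\label{half}
(ND)^d\,T^{t-d}\leq\nu/2\qquad(1\leq d\leq t).
\end{equation}

Extend $K$ so that the model $(\cB,\cM)$ of \ref{MB} exists. Let $\cE_j\subset\cE$ be the saturated submodule of sections that vanish to order at least $j$ at the origin along $U$. Lemma \ref{zero} gives $\cE_T=0$. Let $\nu_j$ be the rank of $\cE_j/\cE_{j+1}$, and give this quotient its induced metrics. Taking the leading term along $U$ defines an injection
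\[ \phi_j\colon(\cE_j/\cE_{j+1})_K\longrightarrow\Sym^jU^\vee,\qquad\theta\longmapsto\sum_{|\alpha|=j}\frac{\partial^\alpha(\theta/\theta_0)(0)}{\alpha!}\,z^\alpha.\]
Here $\partial_1,\dots,\partial_t$ is a basis of $U$ with dual basis $z_1,\dots,z_t$, and $\theta_0$ is a local generator with $\theta_0(0)=1$. The map does not depend on these choices. We will apply \eqref{slope} to $j!\,\phi_j$.

\subsubsection{The finite places}
Let $v$ be a finite place. Norms at $v$ can be computed over $\breve\cO_v$. Choose a basis $(\partial_i)$ of $\cU\otimes\breve\cO_v$, a generator $\theta_0$ of $\cM$ near the zero section with $\theta_0(0)=1$, and a basis $\theta_1,\dots,\theta_\nu$ of $\cE\otimes\breve\cO_v$ adapted to the filtration. The matrix
\[ J=\big(\partial^\alpha(\theta_i/\theta_0)(0)\big)_{|\alpha|<T,\ 1\leq i\leq\nu}\]
is integral and block triangular. The matrix of $j!\,\phi_j$ is obtained from the $j$-th diagonal block by multiplying its rows by the integers $j!/\alpha!$. If we choose a $\nu_j\times\nu_j$ minor in each diagonal block, their product is a $\nu\times\nu$ minor of $J$. Therefore
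\[ \Pi_v:=\prod_{j<T}\|\wedge^{\nu_j}(j!\,\phi_j)\|_v\leq\max_\Delta|\Delta|_v\leq1,\]
where $\Delta$ runs over the $\nu\times\nu$ minors of $J$.

Now let $v\in\Sigma$. By \ref{defm}(i), we can choose the basis $(\partial_i)$ so that its first $d$ members reduce modulo $\pi_v^{m_v}$ to the image of a basis of $\Lie\Gamma$. By \ref{defm}(ii),
\[ h^0(\Gamma_0,u^*\cM)=D^dh^0(\Gamma_0,u^*L)\leq(ND)^d.\]
So Lemma \ref{rank} and \eqref{half} show that $J\bmod\pi_v^{m_v}$ factors through a free module of rank at most $\nu/2$. Lemma \ref{minors} gives $\Pi_v\leq\Nv^{-m_v\nu/2}$. Summing over all finite places, we obtain
\begin{equation}\label{finite}
\frac1{[K:\Q]}\sum_{v\nmid\infty}\log\Pi_v\leq-\frac\nu2I.
\end{equation}

\subsubsection{The infinite places}
Fix $\sigma\colon K\to\C$. Identify $\Lie B_\sigma$ isometrically with $\C^n$, in such a way that $U_\sigma$ is spanned by the first $t$ basis vectors. The period lattice has covolume $\chi$. A section $\theta$ of $L^D$ corresponds to an entire function $\vartheta$ on $\C^n$ with
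\[ \|\theta(\exp z)\|^2=|\vartheta(z)|^2e^{-\pi D|z|^2}.\]
Suppose that $\theta$ has $L^2$-norm $1$. A point of $B_\sigma(\C)$ has at most $(1+4/\rho_\sigma)^{2n}$ preimages in the unit ball, so
\[ \int_{|z|<1}|\vartheta|^2\leq e^{\pi D}\chi\,(1+4/\rho_\sigma)^{2n}.\]
By the mean value inequality, $|\vartheta|\leq M_\sigma:=Ce^{\pi D/2}(1+4/\rho_\sigma)^n$ on the ball $|z|\leq1/2$.

If $\theta\in\cE_j\otimes_\sigma\C$, then $\phi_j(\theta)=\sum a_\alpha z^\alpha$ is the homogeneous part of degree $j$ of $\vartheta|_{U_\sigma}$. Parseval's identity on the torus $|z_1|=\dots=|z_t|=1/(2\sqrt t)$ gives
\[ \|\phi_j(\theta)\|^2=\sum_\alpha\frac{\alpha!}{j!}|a_\alpha|^2\leq\sum_\alpha|a_\alpha|^2\leq(4t)^jM_\sigma^2.\]
Using \eqref{matrix} and $D\leq T$, we conclude that for $j<T$ with $\nu_j>0$,
\begin{equation}\label{infinite}
\frac1{[K:\Q]}\sum_\sigma\log\|j!\,\phi_j\|_\sigma\leq T\log T+C(T+h).
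\end{equation}

\subsubsection{Conclusion}
By \eqref{sym}, we have $\mumax(\Sym^j\cU^\vee)\leq CTh$ for $j<T$. The degree of $\cE$ is the sum of the degrees of the $\cE_j/\cE_{j+1}$. Adding the inequalities \eqref{slope} and inserting \eqref{degE}, \eqref{finite} and \eqref{infinite}, we get
\[ -C\nu h\leq\adeg\cE\leq C\nu T(h+\log T)-\frac\nu2I.\]
Thus $I\leq CT(h+\log T)$. Since $T\leq CN^{n/(n-t)}$, Theorem \ref{D} follows. \qed

\section{Special cycles on unitary Shimura varieties}

We return to the notation of Theorem \ref{A}. We write $\iota$ for the action of $\cO_k$ and put $\delta=\sqrt{d_k}\in\cO_k$.

\subsection{The upper bound}$ $

\begin{proof}[Proof of Theorem \ref{A}]
Let $U\subset\Lie B$ be the subspace on which $k$ acts through the inclusion $k\subset K$. It has dimension $r$ and codimension $s$. By Lemma \ref{maxslope}, the maximal slope is attained on an $\cO_k$-stable abelian subvariety. The slope of such a subvariety of signature $(r',s')$ is $r'/(r'+s')$. Hence $(B,U)$ is semistable.

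The endomorphism $d\iota(\delta)+\delta$ maps $\Lie\cB$ into $\cU$, surjectively on the generic fiber. Since the Rosati involution sends $\delta$ to $-\delta$, its archimedean norms are at most $2|d_k|^{1/2}$. Applying \eqref{slope} to the restrictions of the dual map to the subbundles of $\cU^\vee$, we find
\[ \mumax(\cU^\vee)\leq\mumax\big((\Lie\cB)^\vee\big)+\log(2|d_k|^{1/2}).\]
By \eqref{cotangent}, it follows that $h(B,U)\leq C(\max\{1,h_F(B)\}+\log|d_k|)$.

Let $v$ be a place in the sum, and let $u\colon E_0\to B$ be an $\cO_k$-linear homomorphism over $R_m$ with $0<\deg u^*L\leq N$. On the closed fiber, $u$ is an isogeny onto its image of degree at most $N<p_v$. So $du$ is injective there. Since $p_v\nmid d_k$, the module $\Lie\cB_v$ is the direct sum of its two eigenspaces under $\cO_k$, and the eigencharacters are distinct modulo $\pi_v$. The $\cO_k$-linearity of $u$ thus gives $du(\Lie E_0)\subset\cU_v\otimes R_m$. Finally $h^0(u^*L)=\deg u^*L\leq N$. Hence $i_v(N)\leq m_v(N)$, and we conclude by Theorem \ref{D}.
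\end{proof}

\subsubsection{}\label{count}
Fix $B$, $L$ and $K$. There are $O(N)$ places with $p_v\leq N$ or $p_v\mid d_k$. Every other place with $i_v(N)>0$ contributes at least $\log N$ to the sum. So the number of places with $i_v(N)>0$ is $O(N^{n/s})$.

\subsection{The basic locus and optimality}$ $

\begin{prop}\label{basic}
Suppose that the action of $\cO_k$ on $B$ extends to an order in a CM field $M\supset k$ of degree $2n$, on which the Rosati involution is complex conjugation. Then there are a constant $c_0$ and a set $\mathcal P$ of primes of positive density with the following property. For each place $v$ above $p\in\mathcal P$, there is a nonzero $\cO_k$-linear $u\colon E_{0,\bar v}\to B_{\bar v}$ with $\deg u^*L\leq c_0p^{s/n}$.
\end{prop}

\begin{proof}
Let $M^+$ be the maximal totally real subfield of $M$. Let $\mathcal P$ consist of the primes that split completely in $M^+$ and are inert in $k$. This set has positive density by Chebotarev's theorem. We discard the primes that lie below a place of bad reduction, or that divide $h^0(B,L)$ or the index of the order in $\cO_M$.

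Let $v\mid p\in\mathcal P$. The idempotents of $\cO_{M^+}\otimes\Z_p$ give a decomposition
\[ B_{\bar v}[p^\infty]=X_1\times\dots\times X_n\]
which is orthogonal for the polarization. Each $X_i$ is principally polarized of height $2$ and has an action of $\cO_k\otimes\Z_p=\Z_{p^2}$, so it is supersingular. Over an algebraically closed field, such a group with its action is determined by the character of $\Z_{p^2}$ on its Lie algebra. Therefore $r$ of the $X_i$ are isomorphic to $E_{0,\bar v}[p^\infty]$, and the other $s$ are isomorphic to the same group with the conjugate action. The $\Z_{p^2}$-module $\Hom_{\cO_k}(E_{0,\bar v}[p^\infty],X_i)$ is free of rank one. It is generated by an isomorphism in the first case and by an isogeny of degree $p$ in the second.

The polarizations give $\Lambda_v=\Hom_{\cO_k}(E_{0,\bar v},B_{\bar v})$ a positive definite hermitian form with $(u,u)=\deg u^*L$. Both abelian varieties are supersingular, so Tate's theorem gives
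\[ \Lambda_v\otimes\Z_\ell=\Hom_{\cO_k}(E_{0,\bar v}[\ell^\infty],B_{\bar v}[\ell^\infty])\]
for every prime $\ell$, including $\ell=p$. Hence $\Lambda_v$ has rank $n$ over $\cO_k$, and its hermitian determinant has $p$-adic valuation $s$. For $\ell\neq p$, the $\ell$-adic valuation of the determinant is computed on the Tate modules in characteristic zero. It is thus independent of $v$, and it is zero for almost all $\ell$.

It follows that $\Lambda_v$ is a euclidean lattice of rank $2n$ and covolume $O(p^s)$. Minkowski's theorem gives a nonzero $u$ with $(u,u)=O(p^{s/n})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Choose a totally real field $M^+$ of degree $n$ and put $M=M^+k$. Choose a CM type of $M$ in which exactly $r$ embeddings restrict to the given embedding of $k$. Let $B$ be an abelian variety of this type with an action of $\cO_M$ and a compatible symmetric ample bundle, all defined over $K$. The action of $M$ preserves $U$, and $B_{\bar K}$ has no nonzero proper $\cO_M$-stable abelian subvariety. So $B$ is semistable for its signature by Lemma \ref{maxslope}.

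By Proposition \ref{basic}, we have $i_v(N)\geq1$ for all $v$ above the primes $p\in\mathcal P$ with $N<p\leq(N/c_0)^{n/s}$. As $n/s>1$, the sum of $\log p$ over these primes is at least $cN^{n/s}$ for large $N$, by Chebotarev's theorem.
\end{proof}

\subsection{Supersingular factors at inert primes}$ $

An abelian variety without CM can acquire the factor $E_0$ at half of all primes. In that case Theorem \ref{A} bounds the degree of the factor from below.

\begin{cor}
Let $(A,L)$ be a polarized abelian variety over $\Q$ of odd dimension $n$ with $\End(A_{\bar\Q})=\cO_k$, of signature $(r,s)$ with $r>s\geq1$. For all but finitely many primes $p$ inert in $k$, there is a nonzero homomorphism $f\colon E_0\to A$ over $\bar{\mathbb F}_p$. Let $N_p$ be the least value of $\deg f^*L$. If $0<\varepsilon<s/n$, then
\[ N_p>p^{s/n-\varepsilon}\]
for all but $O(x^{1-\varepsilon})$ of these primes $p\leq x$.
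\end{cor}

\begin{proof}
The trace of $\delta$ on $\Lie A$ is $(r-s)\delta\neq0$. So the Galois group acts on $\End(A_{\bar\Q})$ through its natural action on $k$. At an inert prime of good reduction, Frobenius therefore interchanges the two eigenspaces of $k$ on the $\ell$-adic Tate module. Its characteristic polynomial is thus $P(X^2)$, where $P\in\Q[X]$ has degree $n$ and all its roots have absolute value $p$. As $n$ is odd, $p$ or $-p$ is a root of $P$. By Tate's theorem the reduction has a supersingular factor, which receives a nonzero map from $E_0$ over $\bar{\mathbb F}_p$.

Given $f\neq0$, put $f_\pm=\iota(\delta)f\pm f\iota(\delta)$. Then $f_+$ is $\cO_k$-linear, and $f_-$ is linear for the conjugate action on $A$. At least one of them is nonzero, and $\deg f_\pm^*L\leq4|d_k|\deg f^*L$. Since $A$ is geometrically simple, \ref{count} applies to both actions over a suitable number field, with exponents $n/s$ and $n/r<n/s$. So only $O(N^{n/s})$ primes have $N_p\leq N$. Now take $N=x^{s/n-\varepsilon}$.
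\end{proof}

For example, let $F\in\Q[x]$ have Galois group $S_m$, where $m=\deg F\geq9$ is an odd multiple of $3$. The Jacobian of $y^3=F(x)$ has geometric endomorphism ring $\Z[\zeta_3]$ by \cite{Zarhin}, with $n=m-2$ and $s=m/3-1$. The exponent $s/n$ tends to $1/3$ as the genus grows.

\section{CM factors of arbitrary abelian varieties}

\subsection{Reduction to a semistable subspace}$ $

\subsubsection{}
We use the notation of Theorem \ref{C} and put $g=\dim A$, $g_0=\dim A_0$. After extending $K$, we may assume that it contains the Galois closure of $E$ and that $L$ is symmetric. Let
\[ B=\Hom_\Z(\cO_E,A),\]
with $\cO_E$ acting by $(a\varphi)(b)=\varphi(ab)$. A $\Z$-basis $(a_i)$ of $\cO_E$ identifies $B$ with $A^{2g_0}$. We let $L_B$ be the product bundle. We have $\Lie B=\bigoplus_{\tau\colon E\to K}(\Lie B)_\tau$, and each summand has dimension $g$. For a set $\Psi$ of $g_0$ embeddings, put
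\[ U_\Psi=\bigoplus_{\tau\in\Psi}(\Lie B)_\tau.\]
This subspace has half the dimension of $\Lie B$.

\begin{lemma}\label{ssPsi}
Under the hypothesis of Theorem \ref{C}, each pair $(B,U_\Psi)$ is semistable.
\end{lemma}

\begin{proof}
We work over $\bar K$. Let $\mathcal D=\End(A)\otimes\Q$, with center $\prod_iZ_i$. Let $A_i$ be the isotypic part of $A$ corresponding to the field $Z_i$. Let $B'$ be the largest abelian subvariety of maximal slope.

Both $E$ and $\mathcal D$ act on $B$ up to isogeny and preserve $U_\Psi$, and both are spanned by isogenies. So $B'$ is stable under $E\otimes\mathcal D$ by Lemma \ref{maxslope}. The trace form of $E$ identifies $\Hom(A,B)\otimes\Q$ with $E\otimes\mathcal D$. Under this identification $\Hom(A,B')\otimes\Q$ is a two-sided ideal, so it is generated by a central idempotent $e=(e_i)\in\prod_iE\otimes Z_i$. Since $B'$ is generated by images of $A$, we get $B'=eB$.

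We claim that $\Lie B'$ is free over $E\otimes\bar K$. It is the direct sum of the modules $e_i(E\otimes\Lie A_i)$. If $E\otimes Z_i$ is a field, then $e_i$ is $0$ or $1$ and the summand is free. If $Z_i$ is totally real, the Hodge decomposition shows that $\Lie A_i$ is free over $Z_i\otimes\bar K$. The summand is then free over $e_i(E\otimes Z_i)\otimes\bar K$, which is itself free over $E\otimes\bar K$. This proves the claim. It follows that $B'$ has slope $1/2$.
\end{proof}

\subsection{The bound and its optimality}$ $

\begin{proof}[Proof of Theorem \ref{C}]
Let $v$ be a place of good reduction for $A$ and $A_0$, with $p_v$ unramified in $E$. Let $f\colon A_{0,\bar v}\to A_{\bar v}$ be nonzero of size at most $N$. The formula $u(x)(b)=f(bx)$ defines a nonzero $\cO_E$-linear map $u\colon A_{0,\bar v}\to B_{\bar v}$. Its image $\Gamma$ has an action of $\cO_E$, so $2\dim\Gamma$ is a multiple of $[E:\Q]$. Thus $\dim\Gamma=g_0$, and $u$ is an isogeny onto $\Gamma$.

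Choose an integer $c_1$ such that $c_1L_0-\sum_ia_i^*L_0$ is ample. We have $u^*L_B=\sum_ia_i^*f^*L$, so $c_1NL_0-u^*L_B$ is nef. Hence
\[ h^0(\Gamma,L_B)\leq h^0(A_{0,\bar v},u^*L_B)\leq(c_2N)^{g_0},\]
with $c_2\geq1$ independent of $v$ and $N$.

As $p_v$ is unramified in $E$, the de Rham homology of $\Gamma$ is free of rank one over $\cO_E\otimes\bar{\mathbb F}_{p_v}$. Its quotient $\Lie\Gamma$ is therefore a sum of $g_0$ distinct characters of $\cO_E$. These are the reductions of the members of some set $\Psi$, and $\Lie\Gamma$ lies in the reduction of $U_\Psi$. So the inclusion $\Gamma\subset B_{\bar v}$ shows that $m_v(c_2N)\geq1$ for the pair $(B,U_\Psi)$.

There are finitely many $\Psi$. By Lemma \ref{ssPsi}, Theorem \ref{D} applies to each of them with exponent $2$. The sum of $\log\Nv$ over the places under consideration is thus $O(N^2\log N)$. Only $O(N)$ places have $\Nv\leq N$, so the number of places is $O(N^2)$.
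\end{proof}

\subsubsection{}\label{sharpSiegel}
To see that the exponent is optimal, take $A_0=E_0$. Let $A$ have CM by the ring of integers of a CM field $M_0$ of degree $2g$ that does not contain $k$, with a primitive CM type. Then $A$ is geometrically simple and satisfies the hypothesis of Theorem \ref{C}. The variety $B=\Hom_\Z(\cO_k,A)$ has signature $(g,g)$ and an action of an order in the CM field $M_0k$.

Apply Proposition \ref{basic} to $B$ with a compatible polarization, and compose the resulting maps with the two projections $B\to A$. For a set of primes $p$ of positive density, this gives a nonzero map $E_{0,\bar v}\to A_{\bar v}$ of size $O(p^{1/2})$. Hence, for large $N$, the number of places in Theorem \ref{C} is at least a constant multiple of $N^2/\log N$.

\end{document}
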